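# Wavefunction maxima at the Anderson transition: exact exponents for weak critical hopping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a disordered chain with Gaussian hopping amplitudes of size $b/r$ and on-site potentials that contain a Lorentzian component. The coupling $b$ is small and fixed while the size $N$ diverges. We prove that the eigenfunctions are multifractal, and we determine the scaling of their maximum intensity to first order in $b$. The average maximum decays as $N^{-\xi}$ with $\xi=(2.55\ldots)\rho(E)\,b+o(b)$, where $\rho$ is the density of the potential. The exponents of the moments of the maximum are linear in the order up to $q_c\approx2.4056$ and strictly concave beyond it. The probability of an atypically large maximum decays as an explicit power of $N$, which excludes a Gumbel tail. The proof treats the full Hamiltonian, with no resonance approximation.

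## I. Introduction

At an Anderson transition, eigenfunctions are expected to be multifractal, neither localized nor uniformly spread [2,3]. The standard one-dimensional model has random hopping amplitudes decaying as $r^{-\sigma}$, and it is critical at $\sigma=1$ [4].

Falcão and Lyra [1] studied the largest intensity $\phi_{\rm m}^2=\max_x\phi(x)^2$ in such a chain by exact diagonalization. At $\sigma=1$ they found $\langle\phi_{\rm m}^2\rangle\propto N^{-\xi}$ with a fitted, non-universal exponent, and a distribution that departs from the Gumbel form. They left the analytical treatment open.

The existing theory of this critical point is heuristic. Using Levitov's renormalization of resonant pairs [5], Mirlin and Evers [6] predicted the weak-coupling multifractal exponents and the edge of the singularity spectrum. That edge is expected to govern the maximum, by analogy with logarithmically correlated fields [7]. Fyodorov, Kupiainen and Webb [8] analysed the approximate recursion rigorously, and described its justification from the Hamiltonian as a challenging open problem.

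Rigorous results for Hamiltonians concern other regimes. Gumbel laws for eigenvector maxima are known for Wigner-type matrices [9] and for the Rosenzweig–Porter model [10]. Lower bounds on localization lengths are known for power-law band matrices whose bandwidth grows with $N$ [11]. For localization with power-law hopping, see [12,13]. We know of no proof of multifractality at the critical point.

In this work we give such a proof for small $b$, and we obtain the moment and tail exponents of the maximum. The function $\tau(q)$ and the threshold $q_c$ below are those predicted in [6]. Our contribution is to prove that they govern the true eigenfunctions and their maxima.

We combine Lloyd's Cauchy averaging [14] with the fractional-moment expansion of Aizenman and Molchanov [12], in a block form as in [15]. The main new device is to choose the blocks adaptively, on all length scales, which makes the expansion converge at $\sigma=1$. The lower bounds use a change of measure familiar from branching random walks [16].

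## II. Model and analytical methods

Label the sites of a ring by the integers in $(-N/2,N/2]$. Let $r(x,y)$ be the ring distance and $|x|=r(0,x)$. The real symmetric Hamiltonian is
$$H_{xx}=V_x=V'_x+\gamma c_x,\qquad H_{xy}=\frac{b\,W_{xy}}{r(x,y)}. \tag{1}$$
The $W_{xy}$ are standard Gaussian, the $c_x$ are standard Cauchy, and the $V'_x$ have an arbitrary common law. All are independent, and $\gamma>0$ is fixed. The density $\rho$ of $V_x$ is positive, bounded and Lipschitz.

With $\rho_N$ the mean density of states, averages over normalized eigenfunctions at energy $E$ are
$$\langle F\rangle=\frac1{N\rho_N(E)}\,\mathbb E\sum_\lambda\delta(E-\lambda)F(\phi_\lambda).$$
We write $\operatorname{Prob}$ for the corresponding probability, and $P_q=\sum_x|\phi(x)|^{2q}$.

For a set of sites $\Lambda$, let $1_\Lambda$ be its projection and $G_\Lambda=(H_\Lambda-E)^{-1}$, extended by zero. The norm $\|\cdot\|$ is Euclidean for vectors and Hilbert–Schmidt for matrices. Given a domain $\Omega\ni0$, define
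$$u=e_0-G_{\Omega\setminus\{0\}}He_0,\qquad v=E-\sum_{y\ne0}H_{0y}u(y).$$
Almost surely, $E$ is an eigenvalue of $H_\Omega$ exactly when $V_0=v$, and the eigenfunction is then $u/\|u\|$. Since $\partial\lambda/\partial V_0=\phi_\lambda(0)^2$, integration over $V_0$ gives
$$\mathbb E\sum_\lambda\delta(E-\lambda)\,\phi_\lambda(0)^2F(\phi_\lambda)=\mathbb E\big[\rho(v)F(u/\|u\|)\big]. \tag{2}$$
On the full ring, translation invariance yields $\rho_N(E)\langle P_q\rangle=\mathbb E[\rho(v)\|u\|^{2-2q}]$. We therefore study how $\|u\|$ grows with the domain.

**Conventions.** We take $b$ small and set
$$s=0.99,\quad \delta=\frac1{\ln(1/b)},\quad L=2^{\lceil b^{-0.9}\rceil},\quad \ell=\ln L,\quad t=b\ell,\quad\theta=L^{-\delta/4}.$$
Thus $t\asymp b^{0.1}$, $\ell b^s\asymp b^{0.09}$, and $\theta$ is smaller than any power of $b$.

Constants $C,c>0$ are independent of $b$ and $N$, while $C_b,c_b$ may depend on $b$. The symbol $\lesssim$ hides constants and fixed powers of $\ln(1/b)$. The notation $o(\cdot)$ refers to $b\to0$, uniformly in $N$ and in $E$ on compact sets.

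### Cauchy averaging

**Lemma 1.** Let $K\subset\Lambda$, and fix all variables except $c_K=(c_x)_{x\in K}$. For fixed real matrices $X,X'$ and $z>0$,
$$\mathbb P\big(\|X1_KG_\Lambda1_KX'\|>z\|X1_K\|\,\|1_KX'\|\big)\le C/z .$$
Moreover, the averaged spectral measure of a vector $a$ supported in $K$ has density at most $C\|a\|^2$.

*Proof.* By the Schur formula, $1_KG_\Lambda1_K=(M+\gamma\operatorname{diag}c_K)^{-1}$ with $M$ real symmetric. The function $f(c)=a^TG_\Lambda a$ is holomorphic, with nonnegative imaginary part, when all $\operatorname{Im}c_x<0$. Poisson's formula gives $\mathbb Ee^{i\omega f}=e^{i\omega f(-i,\dots,-i)}$ for $\omega>0$.

Hence $f$ is Cauchy distributed, with a complex parameter of modulus at most $\|a\|^2/\gamma$. The same substitution $c_x\to-i$ at complex energy bounds the averaged spectral measure. Polarization gives the tail bound when $X^T$ and $X'$ are vectors.

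For matrices, apply the vector bound to $X^Tg$ and $X'g'$, with $g,g'$ independent standard Gaussian vectors. Then use the Paley–Zygmund bound $\mathbb P(|g^TZg'|\ge c\|Z\|)\ge c$, valid for every matrix $Z$. ∎

We also use Minami's estimate [17]. Suppose a real symmetric matrix has fixed off-diagonal entries and independent diagonal entries with densities at most $p_x$. Then the number $\mathcal N$ of its eigenvalues in an interval $I$ satisfies
$$\mathbb E\,\mathcal N(\mathcal N-1)\le C\Big(|I|\sum_xp_x\Big)^2. \tag{3}$$
The proof in [17] integrates two diagonal entries against Lebesgue measure, so their laws need not be identical.

### An expansion over all scales

A *cell* is a set of sites $K=\pm[m2^h,(m+1)2^h)$, with integers $m\ge1$ and $h\ge0$. We put $|K|=2^h$, even if the ring truncates $K$, and $\operatorname{rad}K=m2^h$.

To control vectors near a cut at radius $R$, define
$$d_R(x)=\big||x|-R+\tfrac12\big|,\qquad \omega_R(x)=1+\Big(\frac R{d_R(x)}\Big)^{1-\delta},\qquad\|a\|_R=\|\omega_R^{1/2}a\|.$$
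For a cell, let $d_R(K)=\min_Kd_R$ and $\omega_R(K)=1+\big(R/(|K|+d_R(K))\big)^{1-\delta}$. Then $\sum_{x\in K}\omega_R(x)\lesssim|K|\,\omega_R(K)$. The choice $R=0$ gives the unweighted norm.

**Lemma 2.** Let $\Lambda\subset\{0<|x|<D\}$ and let $K$ be a cell. Let $\zeta$ be a random vector or matrix with rows in $K\cap\Lambda$. Assume that $\|\zeta\|\le1$ and that $\zeta$ does not depend on $c_{K\cap\Lambda}$.

Then $G_\Lambda\zeta=\sum_\pi\zeta_\pi$, a finite sum over paths of cells $\pi=(K_0=K,\dots,K_m)$. The term $\zeta_\pi$ is supported in $K_m$, and the term with $m=0$ is $1_KG_\Lambda\zeta$.

Put $\operatorname{rad}\pi=\min_i\operatorname{rad}K_i$. Given the variables attached to the sites $|x|<\operatorname{rad}\pi$, the conditional mean of $\|\zeta_\pi\|_R^s$ is at most a deterministic number $a_\pi$. For $m_0=0,1$, these numbers satisfy
$$\sum_{\pi:\,m\ge m_0}a_\pi\Big(\frac{\operatorname{rad}K}{\operatorname{rad}\pi}\Big)^{s\delta/4}\lesssim(\ell b^s)^{m_0}\Phi(K)^s,\qquad \Phi(K)=\sqrt{|K|\omega_R(K)}\,\Big(\frac D{|K|}\Big)^{1/\ell}.$$

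*Proof.* Let $\mathcal W(K)$ consist of the maximal cells $K'$ with $\operatorname{dist}(K,K')\ge|K'|$. They partition the complement of $K\cup\{0\}$. There are boundedly many of each length: either $\operatorname{rad}K'=|K'|$, or maximality places $K'$ within distance $4|K'|$ of $K$.

For $\zeta$ supported in $S\subset\Lambda$,
$$G_\Lambda\zeta=1_SG_\Lambda\zeta-G_{\Lambda\setminus S}H1_SG_\Lambda\zeta .$$
Start with $S_0=K\cap\Lambda$, split the new source over $\mathcal W(K)$, and iterate. This produces paths with $K_{i+1}\in\mathcal W(K_i)$ and disjoint nonempty sets $S_i=(K_i\cap\Lambda)\setminus\bigcup_{j<i}S_j$. The terms are
$$\zeta_\pi=(-1)^m\mathsf g_mH\cdots\mathsf g_1H\mathsf g_0\zeta,\qquad \mathsf g_i=1_{S_i}G_{\Lambda\setminus\bigcup_{j<i}S_j}1_{S_i}.$$
Apply Lemma 1 successively to $c_{S_0},c_{S_1},\dots$. The source $\zeta$ drops out at the first step. The remaining hopping blocks involve disjoint independent entries, so we may take
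$$a_\pi=C^{m+1}\Big(\sum_{x\in K_m}\omega_R(x)\Big)^{s/2}\prod_{i=1}^m\big(\mathbb E\|1_{K_i}H1_{K_{i-1}}\|^2\big)^{s/2}.$$

For $K'\in\mathcal W(K)$, put $\eta=|K'|/(|K|+\operatorname{dist}(K,K'))$, so that $\eta\le\min(1,|K'|/|K|)$. Summation of $r^{-2}$ and the triangle inequality give
$$\mathbb E\|1_{K'}H1_K\|^2\le Cb^2\eta\frac{|K|}{|K'|},\qquad\frac{\omega_R(K')}{\omega_R(K)}\le\Big(\frac2\eta\Big)^{1-\delta},\qquad\frac{\operatorname{rad}K}{\operatorname{rad}K'}\le\frac3\eta .$$
Since $1/\ell\le\delta/8$, it follows that
$$\big(\mathbb E\|1_{K'}H1_K\|^2\big)^{1/2}\frac{\Phi(K')}{\Phi(K)}\max\Big(1,\frac{\operatorname{rad}K}{\operatorname{rad}K'}\Big)^{\delta/4}\le Cb\,\eta^{\delta/4}\Big(\frac{|K|}{|K'|}\Big)^{1/\ell}\le Cb\,2^{-|\log_2(|K'|/|K|)|/\ell}.$$
The $s$-th powers sum over $K'$ to at most $C\ell b^s\ll1$. The terminal factor in $a_\pi$ is $\lesssim\Phi(K_m)^s$. Summing the geometric series in $m$ finishes the proof. ∎

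### Growth across one annulus

Choose $n$ with $L^n\le N/4<L^{n+1}$. Set $R_k=L^k$ for $k\le n$, and $R_{n+1}=N$. Define
$$\Lambda_k=\Omega\cap\{0<|x|<R_k\},\qquad A_k=\Lambda_k\setminus\Lambda_{k-1}.$$
Let $u_k,v_k$ denote $u,v$ for the domain $\Lambda_k\cup\{0\}$, and put $J_k=\|u_k\|_{R_k}$. Thus $u_0=e_0$ and $u_{n+1}=u$. Let $\mathcal F_k$ be generated by all variables, including the auxiliary ones introduced below, whose sites satisfy $|x|<R_k$.

For $j<l$ and $\xi=1_{\Lambda_l\setminus\Lambda_j}Hu_j$,
$$u_l-u_j=-G_{\Lambda_l}\xi,\qquad v_l-v_j=\xi^TG_{\Lambda_l}\xi. \tag{4}$$
The second identity follows by evaluating $u_j^T(H-E)u_l$ in both orders.

Fix $k$, and write $R=R_{k-1}$, $A=A_k$, and $Q=\operatorname{diag}(Q_y)$ with $Q_y^2=b/(|y|+R)$. For $|x|<R$ and $y\in A$ we have $r(x,y)\le|y|+R$. We can therefore represent
$$H_{xy}=Q_y^2W'_{xy}+H''_{xy}$$
with independent centered Gaussians, where $W'_{xy}$ is standard. With $\hat u=u_{k-1}/\|u_{k-1}\|$, define
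$$g_y=\sum_xW'_{xy}\hat u(x),\qquad h=Q^2g,\qquad w_k=G_Ah,\qquad Y_k=1+\|w_k\|^2 .$$
The vector $g$ is standard Gaussian and independent of $(\mathcal F_{k-1},H_A)$. Hence $w_k$ is independent of $\mathcal F_{k-1}$. Lemma 2, applied on the $O(\ell)$ cells $\pm[2^h,2^{h+1})$, gives
$$\mathbb E\|w_k\|_{R_{k-1}}^s+\mathbb E\|w_k\|_{R_k}^s\lesssim\ell b^s. \tag{5}$$

For $q>1$, define
$$\tau(q)=4\sqrt{\frac2\pi}\,\rho(E)\int_0^\infty\frac{1-(1+z^2)^{1-q}}{z^2}\,dz=4\sqrt2\,\rho(E)\frac{\Gamma(q-\frac12)}{\Gamma(q-1)}. \tag{6}$$

**Lemma 3.** If $k\le n$ and $\Omega$ contains the whole annulus $R_{k-1}\le|x|<R_k$, then $\mathbb EY_k^{1-q}=1-t\tau(q)+o(t)$.

*Proof.* Let $F(z)=1-(1+z)^{1-q}$ and $S=QG_AQ$. Note that $\sum_yQ_y^2=2t+O(b)$. We first evaluate $\mathbb EF(\|Sg\|^2)$.

If $\mu_i$ are the eigenvalues of $S^{-1}$, then $\|Sg\|^2$ has the law of $\sum_ig_i^2/\mu_i^2$. Let $H'$ be $H$ with every $c_x$ set to zero. Cauchy averaging gives the mean density of the $\mu_i$ as
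$$\frac1\pi\sum_yQ_y^2\operatorname{Im}\mathbb E(H'_A-E-\mu Q^2-i\gamma)^{-1}_{yy}=\sum_yQ_y^2\big[\rho(E+\mu Q_y^2)+O(b)\big]. \tag{7}$$
The last step is the resolvent identity, since each row of the hopping matrix has mean norm $O(b)$. Dominated convergence now gives $\mathbb E\sum_iF(g_i^2/\mu_i^2)=t\tau(q)+o(t)$.

Integrating $F''$ twice and using induction gives
$$0\le\sum_iF(z_i)-F\Big(\sum_iz_i\Big)\le C\sum_{i<j}\min(1,z_i)\min(1,z_j).$$
Levels with $|\mu_i|>1/t$ contribute $O(t^2)$ by (7). For the others, apply (3) to the intervals $[-2^h,2^h]$, with $\sum p_y\le Ct$. The mean of the right side is $O(t^2\ln(1/t))$. Thus $\mathbb EF(\|Sg\|^2)=t\tau(q)+o(t)$.

It remains to control $w_k-Sg=Zg$, where $Z=G_AQ^2-QG_AQ$. Partition $A$ into the maximal cells with $|K|\le\max(1,\delta\operatorname{rad}K)$. There are $\lesssim\ell$ of them, and $Q$ is constant on each up to a factor $1+O(\delta)$.

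By Lemma 1, the diagonal blocks of $Z$ satisfy
$$\sum_K\mathbb E\min(1,\|1_KZ1_K\|^2)\le C\delta t.$$
By Lemma 2 with $m_0=1$, the block off-diagonal part of $G_AQ^2$ has $s$-th moment $\lesssim(\ell b^s)^2\asymp b^{0.18}$. The same bound holds for $QG_AQ$, because $2Q_x^2Q_y^2\le Q_x^4+Q_y^4$.

Therefore $\mathbb E\min(1,\|Zg\|^2)=o(t)$. The bounded function $z\mapsto F(z^2)$ has derivative at most $C\min(1,z)$. Cauchy–Schwarz gives $\mathbb E|F(\|w_k\|^2)-F(\|Sg\|^2)|=o(t)$. ∎

### Errors and their range of dependence

Fix $j<l$. We say that $Z\ge0$ has *size $z$ at order $\sigma$* if $Z\le\sum_{i=0}^jZ_i$, where the $Z_i\ge0$ are $\mathcal F_l$-measurable and
$$\mathbb E[Z_i^\sigma\mid\mathcal F_i]\lesssim\big(z\,\theta^{(j-1-i)_+}\big)^\sigma .$$
We call $Z_i$ the term of *class* $i$. Here $\sigma\le1$, so the $\sigma$-th powers of sizes add under sums. A product of two variables of order $\sigma$ has the product size at order $\sigma/2$. To see this, assign $Z_iZ'_{i'}$ to class $\min(i,i')$ and use Cauchy–Schwarz.

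Let $R=R_j$, and let $\mathcal P$ consist of the maximal cells with $d_R(K)\ge|K|/2$. They partition the nonzero sites, with boundedly many cells of each length. They also satisfy $\omega_{R_l}(K)\le C$.

Suppose a vector $a$ lies on one side of the cut $R$ and is independent of the hoppings across it. Let $K\in\mathcal P$ lie on the other side. Since $r(x,y)\ge d_R(x)+|K|/2$ for $y\in K$,
$$|K|\;\mathbb E\big[\|1_KHa\|^2\,\big|\,a\big]\le Cb^2\min(1,|K|/R)^{1-\delta}\|a\|_R^2 . \tag{8}$$

**Lemma 4.** Let $\Lambda\subset\Lambda_l$, and let $\xi$ be an $\mathcal F_l$-measurable vector or matrix with rows in $\Lambda$. Suppose that, for every $K\in\mathcal P$, the piece $1_K\xi$ does not depend on $c_K$, and
$$\mathbb E\big[(|K|^{1/2}\|1_K\xi\|)^{10}\,\big|\,\mathcal F_j\big]\le\beta_K^{10}.$$
Then $G_\Lambda\xi=\sum_{i\le j}a_i$, with $a_i$ vanishing on $\Lambda_i$. Taking $Z_i=\|a_i\|_{R_l}$, the norm $\|G_\Lambda\xi\|_{R_l}$ has size $z$ at order $0.9$, where
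$$z^{0.9}=e^{l-j}\sum_K\big[\beta_K\max(1,R/|K|)^\delta\big]^{0.9}.$$
If $\xi$ vanishes on $\Lambda_j$, then $\|1_{\Lambda_j}G_\Lambda\xi\|$ obeys this bound with an extra factor $\min(1,R/|K|)^{\delta/4}$ in the bracket.

*Proof.* Apply Lemma 2 to each normalized piece $1_K\xi$, with $D=R_l$. The class of a path is the largest $i\le j$ with $R_i\le\operatorname{rad}\pi$. For $i<j$,
$$\frac{\operatorname{rad}K}{\operatorname{rad}\pi}\ge\frac{|K|}R\,L^{j-1-i}.$$
This supplies the power of $\theta$. It also supplies the extra factor, since paths ending in $\Lambda_j$ have class $i<j$. Restore the norm of the source by Hölder's inequality, using $1/10+1/s\le1/0.9$. ∎

All sources below are conditionally Gaussian or deterministic, so second moments suffice to bound $\beta_K$.

**Lemma 5.** (a) The variable $\|u_l-u_j\|_{R_l}/J_j$ has size $C^{l-j}$ at order $0.9$. Its class-$i$ term is the norm of a vector vanishing on $\Lambda_i$, as in Lemma 4.

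(b) Put $\mathsf e_{j+1}=u_{j+1}-u_j+\|u_j\|w_{j+1}$. Then $\|\mathsf e_{j+1}\|_{R_{j+1}}/J_j$ has size $b$ at order $0.45$.

*Proof.* Part (a) follows from (4), (8) and Lemma 4, because $\ell b^{0.9}\asymp1$.

For (b), write $G=G_{\Lambda_{j+1}}$, $A=A_{j+1}$ and $w=w_{j+1}$. By (4),
$$\mathsf e_{j+1}=-G1_AH''u_j-\|u_j\|(Gh-w).$$
We have $\mathbb E(H''_{xy})^2\le C(R/|y|)\,\mathbb EH_{xy}^2$. So the source $1_AH''u_j/J_j$ has $\beta_K\le Cb\min(|K|/R,R/|K|)^{(1-\delta)/2}$, and its contribution has size $b$.

The vector $h$ is correlated with $G$, and we separate them by resampling. Take an independent copy $\tilde g$ of $g$, and replace $W'_{xy}$ by $W'_{xy}+(\tilde g_y-g_y)\hat u(x)$. The resulting Hamiltonian $\tilde H$ has the law of $H$ and is independent of $g$. Moreover,
$$H-\tilde H=\Delta\hat u^T+\hat u\Delta^T,\qquad\Delta=Q^2(g-\tilde g).$$
Let $\tilde G$ be its resolvent on $\Lambda_{j+1}$. The resolvent identity gives
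$$Gh-w=-\tilde G1_{\Lambda_j}\tilde Hw-(\tilde G\Delta)(\hat u^TGh)-(\tilde G\hat u)(\Delta^TGh).$$
We bound each factor at order $0.9$.

* The vector $w$ is independent of $\mathcal F_j$ and of the hoppings of $\tilde H$ across the cut. By (8) and Lemma 4, $\|\tilde G1_{\Lambda_j}\tilde Hw\|_{R_{j+1}}/\|w\|_R$ has size $b$. By (5), $\|w\|_R$ has size $1$.
* The sources $h$ and $\Delta$ have $\beta_K\le Cb\min(1,|K|/R)$. Hence $\|\tilde G\Delta\|_{R_{j+1}}$ has size $1$, and $|\hat u^TGh|\le\|1_{\Lambda_j}Gh\|$ has size $b$.
* The matrix source $1_{\Lambda_j}$ has $\beta_K\le|K|$, so $\|\tilde G\hat u\|_{R_{j+1}}$ has size $R$. Lemma 1, applied to $c_A$, shows that $|\Delta^TGh|$ has size $b^2/R$.

Each of the three products therefore has size at most $b$ at order $0.45$. ∎

## III. Results

The computation in (7) also gives the density of states, $\rho_N(E)=\rho(E)+O(b)$. In particular, it is bounded away from zero.

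By (6), $\tau$ is increasing and strictly concave, with $\tau(1)=0$ and $\tau(q)\asymp\sqrt q$ at infinity. So $\tau(q)/q$ has a unique maximizer $q_c$, whose value is $q_c\approx2.4056$ [6]. Define
$$\alpha_c=\frac{\tau(q_c)}{q_c}=\tau'(q_c)\approx2.55\,\rho(E),\qquad f(\alpha)=\inf_{q>1}\,[q\alpha-\tau(q)].$$
We write $Z_N\doteq N^{ba}$ when
$$\lim_{b\to0}\ \limsup_{N\to\infty}\Big|\frac{\ln Z_N}{b\ln N}-a\Big|=0 .$$
The thermodynamic limit is thus taken first, at fixed $b$.

**Theorem.** For the Hamiltonian (1) and every energy $E$:

**(a)** $\langle P_q\rangle\doteq N^{-b\tau(q)}$ for every $q>1$.

**(b)** The moments of the maximum satisfy
$$\langle\phi_{\rm m}^{2p}\rangle\doteq\begin{cases}N^{-bp\alpha_c},&0<p\le q_c,\\[2pt] N^{-b\tau(p)},&p\ge q_c.\end{cases}$$

**(c)** $\operatorname{Prob}(\phi_{\rm m}^2\ge N^{-b\alpha})\doteq N^{bf(\alpha)}$ for $0<\alpha<\alpha_c$.

**(d)** For every $\varepsilon>0$ and all sufficiently small $b$, with probability tending to one as $N\to\infty$,
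$$N^{-Cb^{0.9}}\le\phi_{\rm m}^2\le N^{-b(\alpha_c-\varepsilon)}.$$

Lemmas 3 and 5 suggest that $\|u\|^2\approx\prod_kY_k$. The theorem concerns rare events, so we must show that the failures of this approximation are negligible at the level of large deviations.

### Exceptional scales

For $0\le i<l\le n+1$, let $B_{il}\in\mathcal F_l$ be the union of the following events.

1. For some $j\in[i,l)$, the class-$i$ term in Lemma 5(a) exceeds $b^{-(l-j)+5(j-1-i)_+}$.
2. The class-$i$ term in Lemma 5(b), with $j=l-1$, exceeds $b^{0.6+(l-2-i)_+}$.
3. $i=l-1$ and $\|w_l\|_{R_l}>b^{-0.1}$.
4. $i=0$ and $J_{l-1}>b^{-2l}$.

Lemma 5, (5) and Markov's inequality give
$$\mathbb P(B_{il}\mid\mathcal F_i)\le b^{0.15+0.01(l-i)}. \tag{9}$$
The largest contributions come from events 2 and 3, and they are $\lesssim b^{0.18}$.

Call $j$ *regular* if no $B_{il}$ with $i\le j<l$ occurs. For regular $j\le n$ and all $l>j$,
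$$\big|\,\|u_{j+1}\|-Y_{j+1}^{1/2}\|u_j\|\,\big|\le3b^{0.6}J_j,\qquad J_{j+1}\le2b^{-0.1}\|u_j\|+3b^{0.6}J_j, \tag{10}$$
$$J_l\le b^{-2(l-j)}J_j,\qquad\|u_l\|\ge\|u_j\|-4b^{0.6}J_j . \tag{11}$$
The first three bounds follow by summing the thresholds. For the first, note that $u_j$ and $w_{j+1}$ have disjoint supports.

For the last bound, restrict to $\Lambda_j\cup\{0\}$. The first increment there is $\mathsf e_{j+1}$. For $m\ge j+2$, only classes $i<j$ contribute to $1_{\Lambda_j}(u_m-u_{m-1})$. Its norm is therefore at most
$$2b^{-1+5(m-1-j)}J_{m-1}\le2b^{-1+3(m-1-j)}J_j,$$
and these bounds sum to at most $3b^2J_j$.

Call $j$ *balanced* if $J_j\le b^{-0.2}\|u_j\|$, and *good* if it is both regular and balanced. The index $0$ is balanced. From (10) we obtain two implications:

* If $j$ is good, then $j+1$ is balanced and $\|u_{j+1}\|/\|u_j\|$ lies within a factor $1\pm3b^{0.4}$ of $Y_{j+1}^{1/2}$.
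* If $j$ is regular and $j+1$ is not balanced, then $J_{j+1}\le b^{0.4}J_j$.

**Lemma 6.** If $\nu$ indices are irregular, then at most $21\nu$ indices are not good. For every fixed $M>1$ and small $b$, we have $\mathbb EM^\nu\le e^{(n+1)b^{0.15}}$.

*Proof.* Consider a maximal run $I=\{j+1,\dots,k\}$ of indices that are not good. Its first index is balanced, hence irregular. So $I$ contains $\nu_I\ge1$ irregular indices.

Let $d$ count the pairs of consecutive regular indices in $I$. Then $|I|-d\le2\nu_I+1$, and each such pair reduces $J$ by a factor $b^{0.4}$. Applying (11) across the remaining stretches gives
$$J_k\le b^{0.4d-2(|I|-d)}J_j.$$
But $j$ is good, so (11) also gives $J_k\ge\|u_j\|/2\ge bJ_j$. Hence $d\le18\nu_I$ and $|I|\le21\nu_I$. For a run starting at $0$, set $J_{-1}=1$, use event 4 to reach the first regular index, and use $J_k\ge1$.

The irregular indices are covered by the intervals $[i,l)$ for which $B_{il}$ occurs. By Vitali's covering lemma, a disjoint subfamily has total length at least $\nu/3$. For disjoint intervals, the bounds (9) multiply by successive conditioning. Therefore
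$$\mathbb EM^\nu\le\exp\Big[(n+1)\sum_{m\ge1}M^{3m}b^{0.15+0.01m}\Big].\qquad∎$$

### Upper bounds

Fix $M\ge2$. Use the first implication above between consecutive good indices, and (11) across the other stretches. Lemma 6 gives
$$\|u\|^2\ge(1-3b^{0.4})^{2n+2}\,(4M)^{-42\nu}\prod_{k=1}^{n+1}\min(Y_k,M).$$
The $Y_k$ are independent and at least $1$. For full annuli, Lemma 3 gives $\mathbb P(Y_k>M)\le Ct$, and hence
$$\mathbb E\min(Y_k,M)^{1-q'}\le1-t\big[\tau(q')-CM^{1-q'}\big]+o(t).$$

Raise the lower bound on $\|u\|^2$ to the power $1-q$. Separate the factor containing $\nu$ by Hölder's inequality, with $q'$ slightly above $q$, and take $M$ large. By Lemma 6, that factor costs only $e^{o(t)(n+1)}$.

We conclude that, for every $\varepsilon>0$, all small $b$, and every $\Omega\supset\{|x|<R_*\}$ with $1\le R_*\le N$,
$$\mathbb E\|u\|^{2-2q}\le C\,R_*^{-b\tau(q)}N^{\varepsilon b}. \tag{12}$$

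With (2), this proves the upper bound in (a). Since $\phi_{\rm m}^{2q}\le P_q$, the upper bounds in (b), (c) and (d) follow from the inequalities of Jensen and Markov.

For the lower bound in (d), Lemma 5(a) gives $\mathbb E\|u\|^{0.9}\le C_bN^{C/\ell}$. Equation (2) gives $\operatorname{Prob}(\phi_{\rm m}^2<z)\le C\,\mathbb P(\|u\|^2>1/z)$, and Markov's inequality completes (d).

### Lower bounds

Let $\Omega$ be the ring. Fix $q>1$ and a small $\varepsilon>0$, and put $\alpha=\tau'(q)$. Let $\hat{\mathbb P}$ have density $\prod_{k\le n}Y_k^{1-q}/\mathbb EY_k^{1-q}$ with respect to $\mathbb P$. The $Y_k$ remain independent, and each factor of the density is at most $e^{Ct}$. Hence, for $\mathcal F_k$-measurable $Z\ge0$,
$$\hat{\mathbb E}[Z\mid\mathcal F_i]\le e^{Ct(k-i)}\,\mathbb E[Z\mid\mathcal F_i]. \tag{13}$$
Call a sequence of events *rare* if its $\hat{\mathbb P}$-probabilities are at most $C_be^{-ctk}$. Note that $e^{tk}\asymp R_k^b$.

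Put $S_k=\sum_{m\le k}\ln Y_m$, and consider the conditions
$$|S_{k-1}-\alpha t(k-1)|\le\varepsilon tk, \tag{14}$$
$$|v_k-v_{k-1}|\le C_*R_k^{-1/2}J_{k-1}^2, \tag{15}$$
$$\|u_k-u_{k-1}\|_\infty^2\le R_k^{-b(\alpha_c-3\varepsilon)}J_{k-1}^2 . \tag{16}$$

Lemma 3 gives $\hat{\mathbb E}Y_k^\eta=1+t[\tau(q)-\tau(q-\eta)]+o(t)$ for small fixed $|\eta|$. By Chernoff's bound, failure of (14) is rare.

For (15), the source in (4) satisfies $\mathbb E[\|\xi\|^2\mid\mathcal F_{k-1}]\le Cb^2R_{k-1}^{\delta-1}J_{k-1}^2$. By Lemma 1 and (13), condition (15) fails with $\hat{\mathbb P}$-probability at most $C_bR_k^{-1/4}/C_*$.

Condition (16) prevents the newly added sites from carrying a larger intensity than the origin.

**Lemma 7.** Failure of (16) is rare.

*Proof.* Write $R=R_k$, $G=G_{\Lambda_k}$ and $\xi=1_{A_k}Hu_{k-1}/J_{k-1}$. Split $\xi=\xi'+\xi''$, where $\xi'$ collects the cells of $\mathcal P$, for the cut $R_{k-1}$, with $|K|\le R_{k-1}^{1-3\alpha_cb}$.

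By (8) and Lemma 4, $\|G\xi'\|$ has size $C_bR^{-\alpha_cb}$. The powers of $\theta$ absorb the factors in (13). So $\|G\xi'\|^2\le R^{-\alpha_cb}$ outside a rare event.

For the other part, let $|G|=(G^2)^{1/2}$. Cauchy–Schwarz gives
$$\|G\xi''\|_\infty^2\le\big(\xi''^T|G|\xi''\big)\max_y|G|_{yy}. \tag{17}$$

By (8), $\mathbb E[\|\xi''\|^2\mid\mathcal F_{k-1}]\le C_bR^{-1+3\alpha_cb\delta}$. By Lemma 1, an eigenvalue lies within $R^{-2}$ of $E$ with probability $O(1/R)$, and this event is rare. The remaining spectrum contributes at most $C\|\xi''\|^2\ln R$ to the $c_{A_k}$-average of $\xi''^T|G|\xi''$. So the first factor in (17) is at most $R^{-1+\varepsilon b}$ outside a rare event.

For the second factor, we remove the deep interior. Let $i=\lfloor(1-\sqrt b)k\rfloor$, $\Lambda'=\Lambda_k\setminus\Lambda_i$ and $G'=G_{\Lambda'}$. Then
$$G-G'=\Psi\,1_{\Lambda_i}G1_{\Lambda_i}\Psi^T,\qquad\Psi=1_{\Lambda_i}-G'H1_{\Lambda_i}.$$
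Apply (8) to each column, and Lemma 4 with $j=i$. This gives $\|\Psi\|$ size $C^{k-i}R_i^{1/2}$. Lemma 1 then yields
$$\mathbb E\|G-G'\|^{0.45}\le C_bR^{0.45(1-\sqrt b/2)}.$$
The total change of measure costs at most $C_bR^{Cb}$. Hence $\|G-G'\|\le R^{1-\sqrt b/4}$ outside a rare event. For symmetric matrices, $\|\,|G|-|G'|\,\|\le\|G-G'\|$ in Hilbert–Schmidt norm, so it remains to bound $|G'|_{yy}$.

Eigenvalues farther than $R^{-1/2}$ from $E$ contribute at most $R^{1/2}$. For a closer energy $E'$, apply (2) and (12) with the origin moved to each $y\in\Lambda'$. Take $R_*$ to be the distance from $y$ to the complement of $\Lambda'$. For $k\le n$, embed $\Lambda'$ in a ring of $4R$ sites.

Each value of $R_*$ occurs boundedly often, and $\rho(E')=\rho(E)+O(R^{-1/2})$. So the mean spectral density of $H_{\Lambda'}$ weighted by $P_{q_c}$ is at most $C_bR^{1-b\tau(q_c)+\varepsilon b/2}$. Hölder's inequality gives
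$$\mathbb E\sum_\lambda\delta(E'-\lambda)\|\phi_\lambda\|_\infty^2\le C_bR^{1-b(\alpha_c-\varepsilon/2)}.$$
Integrate this against $|E'-E|^{-1}$, again excluding distances below $R^{-2}$. We find $\max_y|G'|_{yy}\le R^{1-b(\alpha_c-\varepsilon)}$, except with $\mathbb P$-probability $C_bR^{-\varepsilon b/3}$.

The matrix $G'$ is independent of $\mathcal F_i$, so (13) costs only $C_bR^{Cb^{3/2}}$ here. This exception is therefore rare as well. Substituting in (17) proves the lemma. ∎

Let $\mathcal G_k$ be the event that, for every $l\le k$:

* no $B_{il}$ occurs and (15) holds at step $l$;
* (14) and (16) hold at step $l$, provided $l>k_0$.

The constants $k_0$ and $C_*$ will depend on $b$ but not on $N$. With $p_k=\hat{\mathbb P}(\mathcal G_k)$, the bounds above give
$$p_{k-1}-p_k\le\sum_{i<k}p_i\,2^{k-i}b^{0.15+0.01(k-i)}+C_be^{-ctk}\mathbf 1_{k>k_0}+C_bR_k^{-1/4}/C_* .$$

We claim that $p_k\ge(1-b^{0.15})p_{k-1}$ for all $k$. Assume this for the earlier indices. Then $p_i\le2^{k-1-i}p_{k-1}$, so the sum is at most $\frac12b^{0.15}p_{k-1}$. Also $p_{k-1}\ge(1-b^{0.15})^k$ and $b^{0.15}\ll t$. The last two terms are therefore at most $\frac12b^{0.15}p_{k-1}$ once $k_0$ and $C_*$ are large. This proves the claim, and
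$$\hat{\mathbb P}(\mathcal G)\ge c_bN^{-o(b)},\qquad\mathcal G=\mathcal G_{n+1}.$$

On $\mathcal G$ every index is good. Hence $\ln\|u_k\|^2=S_k+O(b^{0.4}k)$ for $k\le n$, and the last step changes $\|u\|$ by a factor between $c_b$ and $C_b$. It follows that
$$c_bN^{b(\alpha-2\varepsilon)}\le\|u\|^2\le C_bN^{b(\alpha+2\varepsilon)},\qquad J_{k-1}^2\le C_bR_k^{b(\alpha+2\varepsilon)}. \tag{18}$$
Summing (15) gives $|v|\le C_b$, so $\rho(v)\ge c_b$. Undoing the change of measure, we obtain for every fixed real $p$
$$\mathbb E\big[\rho(v)\|u\|^{2-2p};\mathcal G\big]\ge c_bN^{-b[\tau(q)+(p-q)\tau'(q)+C\varepsilon]}. \tag{19}$$
Taking $p=q$ completes the proof of (a).

Now let $q>q_c$, so that $\alpha<\alpha_c$, and choose $5\varepsilon<\alpha_c-\alpha$. By (16) and (18), the norms $\|u_k-u_{k-1}\|_\infty$ decay geometrically on $\mathcal G$. So at most $n_0$ sites have $|u(y)|\ge1$, where $n_0$ depends on $b$ but not on $N$.

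For any increasing function $F\ge0$,
$$F(\phi_{\rm m}^2)\ge\frac1{n_0}\sum_xF(\phi(x)^2)\,\mathbf 1\Big\{\#\{y:|\phi(y)|\ge|\phi(x)|\}\le n_0\Big\}.$$
By (2), this implies
$$\langle F(\phi_{\rm m}^2)\rangle\ge c_b\,\mathbb E\big[\rho(v)\|u\|^2F(\|u\|^{-2});\mathcal G\big].$$

For (b), take $F(z)=z^p$ and use (19), with $q$ arbitrarily close to $\max(p,q_c)$ from above. The bracket in (19) approaches $p\alpha_c$ if $p\le q_c$, and $\tau(p)$ otherwise.

For (c), fix a threshold $\alpha_0<\alpha_c$ and take $F(z)=\mathbf 1\{z\ge N^{-b\alpha_0}\}$. Choose $q>q_c$ with $\tau'(q)$ slightly below $\alpha_0$. By (18), $F(\|u\|^{-2})=1$ on $\mathcal G$ for small $\varepsilon$ and large $N$. Equation (19) with $p=0$ gives the exponent $q\tau'(q)-\tau(q)=f(\tau'(q))$. Letting $\tau'(q)\uparrow\alpha_0$ completes the proof. ∎

## IV. Summary and Conclusion

We proved that the critical chain (1) has multifractal eigenfunctions at every sufficiently small fixed coupling. Its participation-ratio exponents agree, to first order in $b$, with the Levitov–Mirlin–Evers prediction. For this family, the exponent of the average maximum studied in [1] is
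$$\xi=4\sqrt2\,\rho(E)\,b\,\max_{q>1}\frac{\Gamma(q-\frac12)}{q\,\Gamma(q-1)}+o(b).$$

The theorem also identifies how the Gumbel description fails. For $p>q_c$, the ratio $\langle\phi_{\rm m}^{2p}\rangle/\langle\phi_{\rm m}^2\rangle^p$ grows as a power of $N$. Maxima that exceed the mean by a power of $N$ occur with only polynomially small probability. At weak coupling, this rules out both a Gumbel tail and an exponential intensity tail of the form fitted in [1].

The result has three limitations. First, it needs small $b$, Gaussian hoppings and a Lorentzian component of arbitrarily small fixed width. It therefore does not predict the value $\xi\simeq0.413$ measured in [1] for uniform disorder at $b=1$. Second, it determines exponents only, and leaves open the limiting law of the rescaled maximum and the logarithmic corrections proposed in [7]. Third, the high-probability lower bound in (d) is not expected to be sharp.
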